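# The Wiener criterion for quasilinear parabolic equations, and when boundary regularity is independent of the equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t=\operatorname{div}A(x,t,\nabla u)$, where $A$ is monotone, has $p$-growth and is merely measurable in $(x,t)$. For $p>2n/(n+1)$, $p\ne2$, we characterize the regular boundary points of an arbitrary bounded open subset of $\mathbb R^{n+1}$ by a Wiener series that does not involve $A$. We also prove a two-sided pointwise potential estimate. The range of $p$ is sharp. For $1<p\le 2n/(n+1)$, Wiener's condition is neither sufficient nor necessary, even in cylinders and for continuous coefficients arbitrarily close to $1$.

## 1. Introduction

Let $n\ge1$, $1<p<\infty$, $p'=p/(p-1)$ and $p_c=2n/(n+1)$. We study
$$\mathcal Lu:=u_t-\operatorname{div}A(x,t,\nabla u)=0.\tag{1.1}$$
Here $A:\mathbb R^{n+1}\times\mathbb R^n\to\mathbb R^n$ is measurable in $(x,t)$, continuous and strictly monotone in $\xi$, and
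$$A(x,t,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad |A(x,t,\xi)|\le\Lambda|\xi|^{p-1}.$$
We call such $A$ *admissible*. A boundary point $z_0$ of a bounded open set $\Theta\subset\mathbb R^{n+1}$ is *regular* if the upper Perron solution $\overline Hf$ tends to $f(z_0)$ at $z_0$ for every $f\in C(\partial\Theta)$.

### Known results

For elliptic equations, regularity depends only on $n$ and $p$. This is the theorem of Littman, Stampacchia and Weinberger [LSW] in the linear case, and of Maz'ya [M] and Kilpeläinen–Malý [KM] in general. The point $0\in\partial G$ is regular exactly when
$$\int_0^1\Big(\frac{\operatorname{cap}_p(\overline B_r\setminus G,B_{2r})}{r^{n-p}}\Big)^{1/(p-1)}\frac{dr}r=\infty.\tag{1.2}$$

The heat equation has a Wiener criterion [EG], but no such invariance: by Petrovskiĭ's test [P], $u_t=\Delta u$ and $2u_t=\Delta u$ have different regular points. Björn, Björn, Gianazza and Parviainen [BBGP, Theorem 3.6] found that a constant factor does not matter when $p\ne2$. They recorded an explicit Wiener criterion for $p$-parabolic type equations as a long-standing open problem.

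The best result so far is due to Avelin and Parviainen [AP]. They prove a Wiener criterion in arbitrary bounded open sets for the model equation $u_t=\Delta_pu$, with $n\ge2$, $p>p_c$ and $p\ne2$. Their capacities are Riesz masses of capacitary potentials of that equation.

For general $A$, Wiener-type results were, to my knowledge, confined to cylinders $G\times(t_1,t_2)$. There (1.2) characterizes lateral regularity for the model equation for every $p>1$ ([KL], [BBGP, Theorem 3.9]). For general $A$ and $p>p_c$, see [GLL], [GL1] and the work of Skrypnik cited in [AP]. For $p\le p_c$, Gianazza and Liao [GL2] proved sufficiency with an exponent larger than $1/(p-1)$, and expected this loss to be only technical.

### New results

For compact $K\subset\mathbb R^{n+1}$ define
$$\operatorname{Cap}(K)=\inf\mathcal E(\varphi,F),\qquad \mathcal E(\varphi,F)=\iint\big(|\nabla\varphi|^p+|F|^{p'}+|\varphi_t-\operatorname{div}F|\big)\,dx\,dt .$$
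The infimum is over smooth compactly supported functions $\varphi$ and vector fields $F$, with $0\le\varphi\le1$ and $\varphi=1$ near $K$. This variant of the capacities in [DPP], [AKP] depends only on $n$ and $p$.

For $p\ne2$ and $r,\tau>0$ put
$$Q(r,\tau)=\overline B_r\times[-2\tau,-\tau],\qquad a(r,\tau)=(r^p/\tau)^{1/(p-2)},\qquad m(r,\tau)=a(r,\tau)\,r^n .$$
Thus $a$ and $m$ are the height and the mass for which $Q$ is an intrinsic cylinder. For a monotone set function $\nu$ and $j\in\mathbb Z$, let
$$\alpha_j(\nu)=\sup\big\{a(r,2^{-j}):\ r>0,\ \nu(Q(r,2^{-j}))\ge m(r,2^{-j})\big\},\qquad \mathcal P(\nu)=\sum_{j\in\mathbb Z}\alpha_j(\nu),$$
with $\sup\emptyset=0$.

**Theorem A (Wiener criterion).** *Let $n\ge1$, $p>p_c$, $p\neq2$, and let $A$ be admissible. Let $\Theta$ be bounded and open with $0\in\partial\Theta$. Put $E=\mathbb R^{n+1}\setminus\Theta$ and $\operatorname{Cap}_E=\operatorname{Cap}(E\cap\,\cdot\,)$. Then $0$ is regular for (1.1) if and only if*
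$$\sum_{j\ge0}\alpha_j(\varepsilon\operatorname{Cap}_E)=\infty\quad\text{for every }\varepsilon>0.\tag{1.3}$$
*If $p<2$, it suffices to test $\varepsilon=1$.*

**Theorem B (two-sided potential estimate).** *Let $n,p,A$ be as in Theorem A. Let $u\ge0$ be a bounded weak supersolution in $\mathbb R^{n+1}$ that vanishes before some time, and let $\mu=\mathcal Lu$. Then, with $C=C(n,p,\Lambda)$,*
$$C^{-1}\mathcal P(C^{-1}\mu)\le \operatorname*{ess\,lim\,inf}_{z\to0}u(z)\le C\,\mathcal P(C\mu).$$

By translation this holds at every point. It is a parabolic counterpart of the Wolff potential estimate of [KM]. Upper bounds by other potentials were proved in [LSS], [LS]; I know of no earlier matching pair of bounds.

**Theorem C (failure for $p\le p_c$).** *Let $1<p\le p_c$ and $0<\varepsilon<1/2$. For each of (a) and (b) there are a continuous $b:\mathbb R^{n+1}\to[1-\varepsilon,1+\varepsilon]$, smooth off the origin, and a bounded open $G\subset\mathbb R^n$ with $0\in\partial G$, such that for*
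$$u_t=\operatorname{div}\big(b(x,t)|\nabla u|^{p-2}\nabla u\big)\tag{1.4}$$
*in $G\times(-1,1)$:*

*(a) condition (1.2) holds, but the origin is irregular;*

*(b) condition (1.2) fails, but the origin is regular.*

Part (a) refutes the expectation in [GL2]. Theorems A and C, the cylinder criterion for the model equation, and Petrovskiĭ's test together give the complete parabolic analogue of [LSW].

**Theorem D.** *Fix $n\ge1$ and $p>1$. All admissible equations have the same regular boundary points in every bounded open subset of $\mathbb R^{n+1}$ if and only if $p>2n/(n+1)$ and $p\ne2$.*

So Theorem A covers exactly the exponents for which a criterion independent of the coefficients can exist. A criterion special to the model equation for $p\le p_c$ is not obtained here.

The shape of the series, and the use of nested cylinders for sufficiency, are as in [AP]. For necessity we propagate a Morrey-type bound on mass in time, and raise the level at each scale in the spirit of [KM]. For $p>2$ this bound is the growth norm of DiBenedetto and Herrero [DH]. The same argument handles $p<2$.

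## 2. Preliminaries

In this section $p>1$ is arbitrary. Functions in differential inequalities are bounded and have $\nabla u\in L^p_{\rm loc}$. A *supersolution* satisfies $\mathcal Lu\ge0$ in distributions, so $\mathcal Lu$ is a Radon measure. Inequalities between functions hold almost everywhere, and $\sup_t$ is an essential supremum. Constants $c,C$ depend only on $n,p,\Lambda$ unless stated otherwise.

For a supersolution, $u_*(z)=\operatorname{ess\,lim\,inf}_{\zeta\to z}u(\zeta)$ equals $u$ almost everywhere [Li]. The *upper class* of $f$ consists of the supersolutions in $\Theta$ with $\liminf u_*\ge f$ on $\partial\Theta$, and $\overline Hf=\inf u_*$ over this class. This is the usual upper Perron solution, because bounded superparabolic functions are precisely the regularized bounded supersolutions. See [KKP] for $p>2n/(n+2)$, and [GKM] for the model equation with $p<2$. Our proofs use only the definition just given.

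Admissibility, with the same $\Lambda$, is preserved by translations and by passing to $\tilde A(x,t,\xi)=-A(x,t,-\xi)$. It is also preserved by the scaling $u\mapsto u(rx,k^{2-p}r^pt)/k$, which divides both $\int u\,dx$ and the measure $\mathcal Lu$ by $kr^n$.

We use existence and comparison for Cauchy–Dirichlet problems in cylinders [Lio, Chapter 2], and the following three facts.

**(F1) Convergence** ([KKP, Theorem 5.3]; for $p\le 2n/(n+2)$ see [BBGP, §2]). An almost everywhere limit of uniformly bounded supersolutions is a supersolution.

**(F2) De Giorgi's lemma** ([DGV, Chapter 3, Lemma 3.1], [Li]). Let $P=B(y,r)\times(s-\tau,s)$ and $0<k'<k$. There is $\nu>0$, depending only on $r,\tau,k,k',n,p,\Lambda$, with the following property. Every supersolution $u\ge0$ in $P$ with $|\{u<k\}|\le\nu$ satisfies $u\ge k'$ in $\frac12P:=B(y,r/2)\times(s-\tau/2,s)$.

Taking $s>0$ small shows that a lower bound in the past half of a neighbourhood of $0$ extends, with arbitrarily small loss, to a full neighbourhood independent of $u$.

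**(F3) Expansion of positivity** ([DGV, Chapter 4, Propositions 4.1 and 5.1]). Let $p\ne2$. There is $R_0(n)>10$, and for each $\alpha>0$ there are $\eta,\theta_0>0$, with the following property. If $h\ge0$ solves (1.1) in $B_{R_0}\times(0,\infty)$ and $|\{h(\cdot,s)\ge k\}\cap B_5|\ge\alpha$, then $h(\cdot,s+\theta_0k^{2-p})\ge\eta k$ in $B_5$.

We also need a chain rule. For $\Phi\in C^2$, writing $A=A(x,t,\nabla w)$, put
$$\mathcal L_\Phi w=\partial_t\Phi(w)-\operatorname{div}(\Phi'(w)A)+\Phi''(w)A\cdot\nabla w .$$
Let $\mu\ge0$ be a measure. Mollify the inequality for $w$ in $(x,t)$, multiply by $\Phi'$ of the mollified function, and pass to the limit. This gives
$$\begin{aligned}\mathcal Lw\le\mu,\quad 0\le\Phi'\le1&\ \Longrightarrow\ \mathcal L_\Phi w\le\mu,\\ \mathcal Lw=\mu,\quad \Phi'\ge k\ge0&\ \Longrightarrow\ \mathcal L_\Phi w\ge k\mu .\end{aligned}\tag{2.1}$$
The conditions on $\Phi'$ are needed only on $[\inf w,\sup w]$. In particular, $\mathcal Lw\le\mu$ implies $\mathcal L(w-l)_+\le\mu$, and $\min(u,l)$ is a supersolution whenever $u$ is. Also, the energy and the measure of a supersolution are locally bounded in terms of $\sup|u|$ (Caccioppoli's inequality).

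**Lemma 2.1.** *Let $Z=B\times(t_1,t_2)$ with $B$ a ball, let $K\subset Z$ be compact, and let $\lambda>0$. There is a decreasing sequence of supersolutions $v_i:Z\to[0,\lambda]$, each equal to $\lambda$ near $K$, whose limit $v$ is a supersolution in $Z$. Extended by zero, $v$ is a subsolution in $\mathbb R^{n+1}\setminus K$.*

We call $v$ the *potential of $K$ in $Z$ of height $\lambda$*.

*Proof.* Take open sets $U_i\Subset Z$ containing $K$ whose closures decrease to $K$, with $U_{i+1}\subset U_i$. Solve $\mathcal Lv_{i,k}=k\mathbf 1_{U_i}(\lambda-v_{i,k})$ with zero initial and lateral values. By comparison, $0\le v_{i,k}\le\lambda$, and $v_{i,k}$ increases in $k$ and decreases in $i$.

Caccioppoli's inequality bounds $k\iint_{U_i}(\lambda-v_{i,k})$ independently of $k$. Hence $v_i=\lim_kv_{i,k}$ equals $\lambda$ on $U_i$. Since $v_{i,k}\ge0$, its zero extension is a subsolution off $\overline U_i$. Now apply (F1), for $A$ and for $\tilde A$. ∎

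Call $E$ **$A$-thick** if for all $0<\eta<\lambda$ and every neighbourhood $\mathcal N$ of $0$, there is a neighbourhood $\mathcal N'$ of $0$ with the following property. Every supersolution $u\ge0$ in $\mathcal N$ with $u\ge\lambda$ near $E\cap\mathcal N$ satisfies $u\ge\lambda-\eta$ in $\mathcal N'$. By (F2), it suffices to obtain this in $\mathcal N'\cap\{t<0\}$.

**Lemma 2.2.** *(i) If $E$ is both $A$-thick and $\tilde A$-thick, then $0$ is regular.*

*(ii) Let $\Theta\subset Z$, let $\mathcal N\Subset Z$ be a neighbourhood of $0$, and let $v$ be the potential of $E\cap\overline{\mathcal N}$ in $Z$ of height $\lambda$. If $v_*(0)<\lambda$, then $0$ is irregular.*

*Proof.* (i) Let $f(0)=0$, $|f|\le M$ and $0<2\eta<M$. Choose a cylinder $Z\ni0$ with $|f|<\eta$ on $\partial\Theta\cap\overline Z$.

If $u$ is in the upper class, then $u\ge-M$ by the minimum principle. The function $M+\min(u,-\eta)$, extended by $M-\eta$, is a nonnegative supersolution in $Z$ and equals $M-\eta$ near $E\cap Z$. Thickness gives $\overline Hf\ge-2\eta$ near $0$.

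Next take a neighbourhood $\mathcal N\Subset Z$ of $0$, and let $v$ be the $\tilde A$-potential of $E\cap\overline{\mathcal N}$ in $Z$ of height $M$. Thickness, applied to each $v_i$, gives $v\ge M-\eta$ near $0$. The function $\eta+M-v$ is an $A$-supersolution in $\Theta$. It is at least $\eta$ everywhere and equals $\eta+M$ off $\overline Z$. So it belongs to the upper class, and $\overline Hf\le2\eta$ near $0$.

(ii) Take a continuous $f$ supported in $\mathcal N$ with $0\le f\le\lambda=f(0)$. Each $v_i$ is in the upper class, so $\overline Hf\le v$ almost everywhere in $\Theta$. Since $v=\lambda$ on $E\cap\mathcal N$, we get $\liminf_{z\to0}\overline Hf(z)\le v_*(0)<f(0)$. ∎

## 3. Lower bounds

In Sections 3–5 we assume $p>p_c$ and $p\ne2$. The condition $p>p_c$ is equivalent to $p-1+p/n>1$.

**Lemma 3.1.** *There are $q>\max(1,p-1)$ and $\theta>0$ with the following property. Let $w\ge0$ in $B_4\times(0,T)$. Assume either that $\mathcal Lw\le\mu$ for a measure $\mu\ge0$, or that $\mathcal Lw\ge0$, in which case put $\mu=0$. If*
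$$T\le M,\qquad \sup_t\int_{B_4}w+\mu(B_4\times(0,T))\le M,$$
*then*
$$\int_0^T\!\!\int_{B_2}w^q\le C(M),\qquad \int_0^T\!\!\int_{B_2}|\nabla w|^{p-1}\le C(M)\,T^\theta .$$

*Proof.* For $\beta>0$ put
$$q_0=p-1-\beta,\qquad q=q_0+p/n,\qquad q_1=(1+\beta)(p-1).$$
Fix $\beta$ so small that $q_0>0$ and $q>\max(1,q_1)$. If $p<2$, require also $q_1\le1$, and put $\vartheta=0$. If $p>2$, put $\vartheta=(q_1-1)/(q-1)$ and require $\vartheta q<q_0$. This is possible because at $\beta=0$ the inequality reduces to $p-2<p-1$. Fix $\ell$ with $\ell-p>\ell\vartheta q/q_0$.

Let $W=1+w$, and let $\zeta\in C_c^\infty(B_4)$ be a cutoff equal to $1$ on $B_2$. Integrating over an arbitrary compact subinterval of $(0,T)$, set
$$X=\iint\zeta^\ell W^{-1-\beta}|\nabla w|^p,\qquad Y=\iint\zeta^{\ell q/q_0}W^q,\qquad Y_1=\iint\zeta^{\ell-p}W^{q_1}.$$
Use (2.1) with $\Phi(0)=0$, taking $\Phi'(w)=1-W^{-\beta}$ in the first case and $\Phi'(w)=W^{-\beta}$ in the second. In both cases $0\le\Phi(w)\le w$. Testing with $\zeta^\ell$ gives
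$$X\le C+C\iint\zeta^{\ell-1}|\nabla w|^{p-1}\le C+CX^{1/p'}Y_1^{1/p}.$$
Hence $X\le C(1+Y_1)$.

Apply the Gagliardo–Nirenberg inequality
$$\int g^{p(n+e)/n}\le C\int|\nabla g|^p\,\Big(\int g^e\Big)^{p/n}$$
with $g=\zeta^{\ell/p}W^{q_0/p}$ and $e=p/q_0$. Since $g^e\le W$, it gives $Y\le C(X+Y_1)$. Hölder's inequality and the mass bound give $Y_1\le CY^\vartheta$. As $\vartheta<1$, all three quantities are bounded by $C(M)$. Finally,
$$\iint_{B_2}|\nabla w|^{p-1}\le X^{1/p'}\Big(\iint_{B_2}W^{q_1}\Big)^{1/p}\le C(M)\,T^{(1-q_1/q)/p}.\qquad∎$$

Put $R_*=2R_0$ and
$$\widehat Q(r,\tau)=B_{R_*r}\times(-3\tau,0),\qquad Q^+(r,\tau)=B_r\times(-\tau/4,0).$$
The next lemma is a form of the weak Harnack inequality (compare [DGV]).

**Lemma 3.2.** *There are $m_*,c_1>0$ such that every supersolution $u\ge0$ in $\widehat Q(1,1)$ with $\sup_{-3<t<-1/2}\int_{B_4}u>m_*$ satisfies $u\ge c_1$ in $Q^+(1,1)$.*

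*Proof.* Let $h$ solve (1.1) in $B_{R_0}\times(0,\infty)$ with zero lateral values and a bounded nonnegative initial datum of mass $1$ supported in $\overline B_4$. The integrals $\int h$ and $\int h^q$ do not increase in time, and the zero extension of $h$ in $x$ is a subsolution. Lemma 3.1, applied on finitely many balls, gives
$$\int h(\cdot,s)^q\le C/s,\qquad \int_0^s\!\!\int|\nabla h|^{p-1}\le Cs^\theta\qquad(0<s\le1).$$
Testing the equation with a cutoff shows that $\int_{B_5}h(\cdot,s)\ge1/2$ for $s\le T_0$, where $T_0\in(0,1]$ is a constant. With $k_0=1/(4|B_5|)$, Hölder's inequality now gives
$$|\{h(\cdot,s)\ge k_0\}\cap B_5|\ge cs^{1/(q-1)}\qquad(0<s\le T_0).$$

It follows that $h\ge c$ on $B_1\times[T_*,12T_*]$ for some constant $T_*$:

- If $p>2$, apply (F3) with $s=T_0$ and varying $k\le k_0$. Take $T_*=T_0+\theta_0k_0^{2-p}$.
- If $p<2$, take $T_*=T_0/12$. Apply (F3) with varying $s\in[T_*/2,T_0]$ and a fixed $k\le k_0$ satisfying $\theta_0k^{2-p}\le T_*/2$.

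Since $p\ne2$, we can define $m_*$ by $m_*^{2-p}T_*=1/4$. By scaling, initial mass $m_*$ gives $h\ge cm_*$ on $B_1\times[1/4,3]$.

Choose a Lebesgue time $t_0\in(-3,-1/2)$ with $\int_{B_4}u(\cdot,t_0)>m_*$. Compare $u$ with the solution that starts at $t_0$ from the multiple of $u(\cdot,t_0)\mathbf 1_{B_4}$ having mass $m_*$. ∎

**Lemma 3.3.** *There are constants $C_1$ and $C(\lambda)$ with the following property. Write $a,m,Q$ for $a(r,\tau),m(r,\tau),Q(r,\tau)$. A supersolution $u\ge0$ in $\widehat Q(r,\tau)$ satisfies $u\ge c_1a$ in $Q^+(r,\tau)$ under either of these conditions:*

*(i) $(\mathcal Lu)(Q)\ge C_1m$;*

*(ii) $u\ge\lambda>0$ near a compact set $K\subset Q$ with $\operatorname{Cap}(K)\ge C(\lambda)m$.*

*Proof.* In case (ii), replace $u$ by $\min(u,\lambda)$. Suppose the conclusion fails. After scaling, Lemmas 3.2 and 3.1 give, over the time interval $(-3\tau,-\tau/2)$,
$$\sup_t\int_{B_{4r}}u\le Cm,\qquad\iint_{B_{2r}}|\nabla u|^{p-1}\le Cmr,\qquad\iint_{B_{2r}}u^{p-1}\le Cmr^p .$$
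Take a cutoff $\psi\in C_c^\infty(B_{2r}\times(-3\tau,-\tau/2))$ equal to $1$ near $Q$, with $|\nabla\psi|\le C/r$ and $|\psi_t|\le C/\tau$. With $\mu=\mathcal Lu$,
$$\int\psi\,d\mu\le\iint\big(u|\psi_t|+|A||\nabla\psi|\big)\le Cm.\tag{3.1}$$
This contradicts (i) if $C_1$ is large.

In case (ii), use (2.1) with $\Phi(u)=\lambda u-u^2/2$. Together with (3.1), it gives $\iint\psi|\nabla u|^p\le C\lambda m$. Put $\varphi=\psi u/\lambda$ and $F=\psi A/\lambda$. Then
$$\iint|\nabla\varphi|^p\le C\lambda^{1-p}m,\qquad \iint|F|^{p'}\le C\lambda^{1-p'}m .$$
Moreover, $\lambda(\varphi_t-\operatorname{div}F)=\psi\mu+u\psi_t-A\cdot\nabla\psi$ has total variation at most $Cm$, by (3.1). Mollifying $(\varphi,F)$ yields
$$\operatorname{Cap}(K)\le C(\lambda^{1-p}+\lambda^{1-p'}+\lambda^{-1})\,m .$$
This contradicts (ii) if $C(\lambda)$ is large. ∎

**Lemma 3.4.** *Let $I\subset\mathbb Z$ be finite, let $r_j>0$ for $j\in I$, and put $a_j=a(r_j,2^{-j})$. There is $J\subset I$ with $\sum_Ja_j\ge c\sum_Ia_j$ such that $\widehat Q(r_j,2^{-j})\subset Q^+(r_i,2^{-i})$ whenever $i<j$ belong to $J$.*

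*Proof.* Let $\omega=1/(2|p-2|)$. Let $J_0$ consist of those $j\in I$ with $a_k\le2^{\omega|k-j|}a_j$ for all $k\in I$.

Given $i\in I$, let $j$ maximize $2^{-\omega|i-j|}a_j$. Then $j\in J_0$ by the triangle inequality, and $a_i\le2^{-\omega|i-j|}a_j$. Hence $\sum_Ia_i\le C\sum_{J_0}a_j$.

For $i<j$ in $J_0$,
$$(r_j/r_i)^p=2^{i-j}(a_j/a_i)^{p-2}\le2^{-(j-i)/2}.$$
Split $J_0$ into residue classes modulo a large constant, and let $J$ be the class with the largest sum. ∎

## 4. The upper bound

**Proposition 4.1.** *Let $w\ge0$ be bounded in $\mathbb R^n\times(-\infty,0)$ and vanish before some time. If $\mathcal Lw\le\mu$ for a measure $\mu\ge0$, then*
$$\operatorname*{ess\,lim\,inf}_{z\to0,\ t<0}w\le C\,\mathcal P(C_2\mu),$$
*where $C$ and $C_2$ depend only on $n,p,\Lambda$.*

Put $d=n+p/(p-2)$, so that $m(\rho,\tau)=\rho^d\tau^{-1/(p-2)}$. Note that $d>0$ if $p>2$, and $d<0$ if $p_c<p<2$. Define a family of balls by
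$$\mathcal F_r=\begin{cases}\{B(0,\rho):\rho\ge r\},&p>2,\\ \{B(x,\rho):|x|+8\rho\le8r\},&p<2.\end{cases}$$
Below, $\rho$ denotes the radius of $B$.

If $B\in\mathcal F_r$, then $4B$ is covered by boundedly many balls of $\mathcal F_r$. For $p>2$ use $4B$ itself. For $p<2$ use balls of radius $\rho/2$ centred in $4B$. In both cases the new radii $\rho_i$ satisfy
$$\sum_i\rho_i^d\le N_0\rho^d,\qquad \rho_i^{p/(p-2)}\ge2\rho^{p/(p-2)},\tag{4.1}$$
where $N_0=N_0(n,p)$. A time is *good* if it is a Lebesgue point of $t\mapsto w(\cdot,t)\in L^1_{\rm loc}$.

**Lemma 4.2.** *There are constants $\delta,L>0$ and $\sigma=2^{-N}\le1/2$ with the following property. Let $w\ge0$ be bounded with $\mathcal Lw\le\mu$, and let $t_0\in(-2\tau,-\tau)$ be good. Assume that for all $B\in\mathcal F_r$,*
$$\int_Bw(\cdot,t_0)\le\delta m(\rho,\tau),\qquad \mu\big(B\times(-2\tau,-\sigma\tau)\big)\le\delta m(\rho,\tau).\tag{4.2}$$
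*Put $a=a(r,\tau)$, and let $r'$ satisfy $a/2\le a(r',\sigma\tau)\le2a$. Then $r'\le r/8$, and the mean of $w$ over $B_r\times(-\tau,-\sigma\tau)$ is at most $Ca$. Moreover, for some good $t_1\in(-2\sigma\tau,-\sigma\tau)$,*
$$\int_B\big(w(\cdot,t_1)-La\big)_+\le\delta m(\rho,\sigma\tau)\quad\text{for all }B\in\mathcal F_{r'}.\tag{4.3}$$

*Proof.* Scale so that $r=\tau=a=1$, and let $I=(t_0,-\sigma)$.

*Step 1: propagating the mass bound.* With $C_0=2N_0+1$ and a suitable $\delta$, we claim that
$$\sup_{t\in I}\int_Bw\le C_0\delta\rho^d\qquad(B\in\mathcal F_1).\tag{4.4}$$
Since $w$ is bounded, this holds whenever $\rho^{d-n}=\rho^{p/(p-2)}$ is large enough. By the second inequality in (4.1) and induction, it suffices to prove (4.4) for $B$ assuming it for the balls covering $4B$. Under this assumption,
$$\sup_I\int_{4B}w+\mu(4B\times I)\le M\rho^d,\qquad M:=N_0(C_0+1)\delta .$$
Rescale with length $\rho$ and height $M\rho^{d-n}$. The mass bound becomes $1$, and $I$ acquires length at most $2M^{p-2}$. If $2M^{p-2}\le1$, Lemma 3.1 gives
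$$\rho^{-1}\int_I\!\int_{2B}|\nabla w|^{p-1}\le CM^{(p-2)\theta}M\rho^d .$$
Test $\mathcal Lw\le\mu$ with a cutoff between $B$ and $2B$, and use (4.2) on the covering balls. We obtain
$$\sup_I\int_Bw\le\big(2N_0+CN_0(C_0+1)M^{(p-2)\theta}\big)\delta\rho^d .$$
Fix $\delta$, small if $p>2$ and large if $p<2$, so that $2M^{p-2}\le1$ and the bracket is at most $C_0$. This proves (4.4), and hence the bound for the mean. The choice of $\delta$ does not depend on $\sigma$. The same use of Lemma 3.1 for $B=B_1$ gives $\int_I\int_{B_1}w^q\le C$.

*Step 2: raising the level.* We have $r'^p=\sigma\,a(r',\sigma)^{p-2}$, so $r'$ is comparable to $\sigma^{1/p}$. Fix $\sigma$ so small that $r'\le1/8$ and, if $p>2$, also $C_0\le\sigma^{-1/(p-2)}$.

Choose a good $t_1\in(-2\sigma,-\sigma)$ with $\int_{B_1}w(\cdot,t_1)^q\le C/\sigma$. For a large constant $L$,
$$\int_{B_1}(w(\cdot,t_1)-L)_+\le CL^{1-q}/\sigma\le\delta m(r',\sigma).$$
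Every ball of $\mathcal F_{r'}$ has $m(\rho,\sigma)\ge m(r',\sigma)$, by the sign of $d$. So (4.3) holds for the balls contained in $B_1$. If $p<2$, these are all the balls. If $p>2$ and $\rho>1$, then (4.4) gives the bound $C_0\delta\rho^d\le\delta m(\rho,\sigma)$. ∎

*Proof of Proposition 4.1.* We first show that there are constants $c_2,C_2$ such that, for $\tau=\sigma^j$, the condition on $\mu$ in (4.2) follows from
$$\beta_j:=\max_{Nj\le i\le N(j+1)}\alpha_i(C_2\mu)<c_2\,a(r,\tau).\tag{4.5}$$
Scale so that $r=\tau=1$.

- If $p>2$, take $c_2=1$. For $\rho\ge1$ and $0\le i\le N$ we have $a(\rho,2^{-i})\ge1$. So (4.5) gives $C_2\mu(Q(\rho,2^{-i}))<m(\rho,2^{-i})$. Sum over $i$ and take $C_2$ large.
- If $p<2$, take $c_2=a(8,\sigma)$. The same reasoning with $\rho=8$ gives $\mu(B_8\times(-2,-\sigma))\le\delta$. This suffices, because the balls of $\mathcal F_1$ lie in $B_8$ and have $\rho^d\ge1$.

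Assume $\mathcal P(C_2\mu)<\infty$ and let $\varepsilon>0$. Put
$$\bar a_j=\varepsilon2^{-|j|}+c_2^{-1}\sum_{k\in\mathbb Z}2^{-|j-k|}\beta_k .$$
Then $1/2\le\bar a_{j+1}/\bar a_j\le2$ and $\sum_j\bar a_j\le3\varepsilon+C\mathcal P(C_2\mu)$. Define $r_j$ by $a(r_j,\sigma^j)=\bar a_j$. Condition (4.5) holds for every pair $(r_j,\sigma^j)$.

Choose $j_0$ such that $w=0$ for $t<-\sigma^{j_0}$, and let $l_j=L\sum_{j_0\le k<j}\bar a_k$. By induction, Lemma 4.2 applies to $(w-l_j)_+$ at the scale $(r_j,\sigma^j)$ for every $j\ge j_0$. Thus the mean of $(w-l_j)_+$ over $B_{r_j}\times(-\sigma^j,-\sigma^{j+1})$ is at most $C\bar a_j$, which tends to $0$.

These cylinders shrink to the origin. Hence the essential lower limit of $w$ is at most $L\sum_j\bar a_j$. Let $\varepsilon\to0$. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem B.* The upper bound is Proposition 4.1.

For the lower bound, take finitely many distinct indices $j$ and radii $r_j$ with $\mu(Q(r_j,2^{-j}))\ge C_1m(r_j,2^{-j})$. Select $J$ by Lemma 3.4. If $u\ge l$ in $\widehat Q(r_j,2^{-j})$, then Lemma 3.3(i) applied to $u-l$ gives $u\ge l+c_1a_j$ in $Q^+(r_j,2^{-j})$. This set contains the next cylinder $\widehat Q$.

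Starting from $l=0$, we obtain $u\ge c_1\sum_Ja_j$ in the last $Q^+$. By (F2), $u_*(0)\ge c_1\sum_Ja_j$. Taking the supremum over all choices gives $u_*(0)\ge c\,\mathcal P(\mu/C_1)$. ∎

We need two elementary bounds:
$$\sup_t\int\varphi^2\,dx\le2\mathcal E(\varphi,F),\qquad \operatorname{Cap}(Q(r,\tau))\le C(r^n+\tau r^{n-p}).\tag{5.1}$$
For the first, write $\varphi_t=\operatorname{div}F+g$, multiply by $\varphi$ and integrate. For the second, take a cutoff and $F=0$. Let $\mathbb B_r$ denote the ball of radius $r$ about $0$ in $\mathbb R^{n+1}$.

**Lemma 5.1.** *Let $v$ be a supersolution in $\mathbb B_2$ with $0\le v\le\lambda\le1$, and let $\mu=\mathcal Lv$. For every compact $S\subset\mathbb B_1$,*
$$\mu(S)\le C\lambda^{\min(p,p')-1}\operatorname{Cap}(S).$$

*Proof.* Let $(\varphi,F)$ be a competitor for $S$, and put $g=\varphi_t-\operatorname{div}F$. Fix a cutoff $\zeta\in C_c^\infty(\mathbb B_2)$ equal to $1$ on $\mathbb B_1$. Then
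$$(\zeta\varphi^3)_t-\operatorname{div}(3\zeta\varphi^2F)=\zeta_t\varphi^3+3\zeta\varphi^2g-3\varphi^2F\cdot\nabla\zeta-6\zeta\varphi F\cdot\nabla\varphi .$$
Young's inequality and (5.1) give $\mathcal E(\zeta\varphi^3,3\zeta\varphi^2F)\le C\mathcal E(\varphi,F)$. We may therefore assume that $\varphi$ and $F$ are supported in $\mathbb B_2$.

Use (2.1) with $\Phi(v)=2\lambda v-v^2/2$, and test with $\varphi^\ell$ for an integer $\ell\ge\max(p,p')$. Substitute $\varphi_t=\operatorname{div}F+g$ and integrate by parts in $x$. This gives
$$\lambda\mu(S)+\Lambda^{-1}\!\iint\varphi^\ell|\nabla v|^p\le C\lambda\iint\varphi^{\ell-1}\big(|\nabla v|^{p-1}|\nabla\varphi|+|F||\nabla v|\big)+C\lambda^2\!\iint\big(|F||\nabla\varphi|+|g|\big).$$
By Young's inequality, $\lambda\mu(S)\le C(\lambda^p+\lambda^{p'}+\lambda^2)\mathcal E(\varphi,F)$. ∎

*Proof of Theorem A.*

**Necessity.** Suppose the series in (1.3) converges for some $\varepsilon$. Fix a cylinder $Z\supset\Theta\cup\mathbb B_2$. For $\lambda,s\in(0,1)$, let $v$ be the potential of $K=E\cap\overline{\mathbb B}_s$ in $Z$ of height $\lambda$. Its measure $\mu$ in $Z$ is supported on $K$, and the zero extension satisfies $\mathcal Lv\le\mu$ in $\mathbb R^{n+1}$.

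By Lemma 5.1 we can fix $\lambda$, independently of $s$, so that $C_2\mu\le\varepsilon\operatorname{Cap}_E$ on compact sets. Proposition 4.1 then gives
$$v_*(0)\le C\sum_{2^{-j}\le s}\alpha_j(\varepsilon\operatorname{Cap}_E).$$
For small $s$ this is less than $\lambda$. By Lemma 2.2(ii), the origin is irregular.

**Sufficiency.** Assume (1.3). Since this condition does not involve $A$, by Lemma 2.2(i) it suffices to show that $E$ is $A$-thick.

Fix $0<\eta<\lambda$ and $\mathcal N$. Let $\varepsilon=1/C(\eta)$, with $C(\eta)$ from Lemma 3.3. By (5.1), the inequality
$$\varepsilon\operatorname{Cap}_E(Q(r,\tau))\ge m(r,\tau)\tag{5.2}$$
implies $a\le C\varepsilon(1+a^{2-p})$. So $a=a(r,\tau)$ is bounded over all pairs satisfying (5.2). For each $j\ge0$ with $\alpha_j(\varepsilon\operatorname{Cap}_E)>0$, choose such a pair $(r_j,2^{-j})$ with $a_j\ge\alpha_j(\varepsilon\operatorname{Cap}_E)/2$. Then $\sum a_j=\infty$.

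Discard the indices with $\widehat Q(r_j,2^{-j})\not\subset\mathcal N$. They contribute a finite sum. Indeed, if $p>2$ then $r_j\to0$. If $p<2$, then $r_j\ge r_0$ forces $a_j\le(2^{-j}r_0^{-p})^{1/(2-p)}$.

Lemma 3.4 now provides a finite nested family $J$ with $c_1\sum_Ja_j\ge\lambda$. Let $u$ be as in the definition of thickness. Suppose $u\ge l$ in $\widehat Q(r_j,2^{-j})$ with $l\le\lambda-\eta$. Then $u-l\ge\eta$ near $E\cap Q(r_j,2^{-j})$, so Lemma 3.3(ii) gives $u\ge l+c_1a_j$ in $Q^+(r_j,2^{-j})$. Iterating from $l=0$, we find $u\ge\lambda-\eta$ in the last $Q^+$, which does not depend on $u$. Hence $E$ is $A$-thick.

**The case $p<2$.** Let $k\ge1$ and suppose $k\nu(Q(r,\tau))\ge m(r,\tau)$. The radius $r'=k^{-1/d}r\ge r$ satisfies $\nu(Q(r',\tau))\ge m(r',\tau)$. Therefore
$$\alpha_j(\nu)\le\alpha_j(k\nu)\le k^{p/(n(p-2)+p)}\alpha_j(\nu),$$
and divergence in (1.3) does not depend on $\varepsilon$. ∎

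**Example.** Let $p_c<p<2$, and suppose $E$ contains a tusk $\{|x-(-t)^{1/p}x_0|<R(-t)^{1/p},\ -T<t<0\}$. Take $r=2(|x_0|+R)\tau^{1/p}$. For small $\tau$, (5.1) bounds $\operatorname{Cap}_E(Q(r,\tau))/m(r,\tau)$ from below, while $a(r,\tau)$ is constant. So the origin is regular for every admissible $A$ (compare [BBGP, §8, Problem 6]).

## 6. Proof of Theorem C

Now $1<p\le p_c$. This means that $p<2\le n$ and
$$\gamma:=\frac{n-p}{p-1}\ge n .$$
We first show that an arbitrarily small change of the coefficient can multiply the stationary solution $|x|^{-\gamma}$ by any prescribed factor at a distant point.

**Lemma 6.1.** *Let $\kappa>0$ and $0<\varepsilon<1/2$. For every sufficiently large $R$ and every $k\in(0,1]$ there are $T>0$, a smooth $b$ on $\mathbb R^{n+1}$, and a smooth radial solution $v$ of (1.4) in $\{x\ne0\}$, such that:*

1. *$|b-1|\le\varepsilon$, and $b=1$ both for $|t|\ge T$ and near $\{|x|=R,\ t=0\}$;*
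2. *$v=k|x|^{-\gamma}$ for $|t|\ge T$, and $v=\kappa R^{-\gamma}$ on $\{|x|=R,\ t=0\}$;*
3. *$0<v\le2(1+\kappa)|x|^{-\gamma}$, and $k/2\le v\le2$ for $|x|=1$.*

*Proof.* Write $r=|x|$ and
$$y(r)=\int_r^Rs^{n-1-\gamma}\,ds,\qquad D=(y^2+t^2)^{1/2},\qquad D_0=R^{n-\gamma},\qquad D_1=y(1).$$
Because $\gamma\ge n$, we have $D_1/D_0\to\infty$ as $R\to\infty$. Considering $r\le R/2$ and $r\ge R/2$ separately, we also have
$$r^{n-\gamma}\le C\max(D,D_0).\tag{6.1}$$

Choose a smooth positive $h=h(D)$ that equals $\kappa$ for $D\le D_0$, equals $1$ near $D_1$, equals $k$ for $D\ge T$, and is monotone on the two intervening intervals. Put $g=(\gamma h)^{p-1}$. On the first interval take a fixed profile in the variable $\log(D/D_0)/\log(D_1/D_0)$, and proceed likewise on the second. Given $\varepsilon'>0$, taking first $R$ and then $T$ large ensures
$$D\big(|\partial h|+|\partial g|\big)+D^2\big(|\partial^2h|+|\partial^2g|\big)\le\varepsilon'\min(h,g),$$
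where $\partial$ denotes differentiation in $(y,t)$.

The function $\Psi=yh+tg$ then satisfies
$$\Psi_y=h\,(1+O(\varepsilon')),\qquad\Psi_t=g\,(1+O(\varepsilon')),\qquad r^{n-\gamma}\Psi_{yy}=O(\varepsilon'h).$$
The last estimate uses (6.1) and the fact that $\Psi_{yy}=0$ for $D<D_0$.

Set $v=r^{-\gamma}\Psi_y$. Then
$$-v_r=r^{-\gamma-1}\big(\gamma\Psi_y+r^{n-\gamma}\Psi_{yy}\big)=\gamma h\,r^{-\gamma-1}(1+O(\varepsilon')).$$
Since $(\gamma+1)(p-1)=n-1$, the coefficient
$$b:=\frac{\Psi_t}{r^{n-1}|v_r|^{p-1}}$$
is $1+O(\varepsilon')$. It equals $1$ wherever $h$ is locally constant. This includes a neighbourhood of $x=0$, since $y\to\infty$ there. Finally,
$$\operatorname{div}(b|\nabla v|^{p-2}\nabla v)=-r^{1-n}\partial_r\Psi_t=r^{-\gamma}\Psi_{ty}=v_t .$$
Properties 1–3 follow when $\varepsilon'$ is small. ∎

The next barrier removes the influence of initial values.

**Lemma 6.2.** *There is $\lambda_*=\lambda_*(n,p)\ge2$ with the following property. Given $\eta>0$, for all small $\delta$ and all $\rho\in(0,\delta)$ there is a smooth $W\ge0$ on $\{\rho\le|x|\le\delta\}\times[-\delta,-\delta/2]$ with $W_t\ge\Delta_pW$. It satisfies $W\ge1$ for $|x|=\rho$ and for $t=-\delta$, and*
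$$W(x,-\delta/2)\le\lambda_*(\rho/|x|)^\gamma+\eta .$$

*Proof.* Put
$$W=\int_{|x|}^{2\delta}\Big((2\gamma\rho^\gamma)^{p-1}s^{1-n}+\vartheta(t)s\Big)^{1/(p-1)}ds,\qquad\vartheta(t)=\delta^{-p}e^{-c\delta^{-p}(t+\delta)} .$$
The first term in the integrand gives $W\ge1$ at $|x|=\rho$, and the second gives $W\ge1$ at $t=-\delta$. We have $-\Delta_pW=n\vartheta$ and
$$W\le C(\rho/|x|)^\gamma+C(\vartheta\delta^p)^{1/(p-1)}\le C .$$
By Hölder's inequality,
$$|W_t|\le C|\vartheta'|\int_{|x|}^{2\delta}|W_r(s,t)|^{2-p}s\,ds\le C|\vartheta'|\,W^{2-p}\delta^p\le n\vartheta$$
if $c$ is small. At $t=-\delta/2$ we have $\vartheta\delta^p=e^{-c\delta^{1-p}/2}$, which tends to $0$ with $\delta$. ∎

### The construction

Take a sequence of solutions $v_j$ from Lemma 6.1, with parameters $\kappa_j,k_j,T_j$, $R_j\ge4$ and $\varepsilon_j\le\varepsilon$, where $\varepsilon_j\to0$. Take also heights $\lambda_j>0$. These are specified below, separately for (a) and (b). Then choose scales
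$$1\gg\delta_1\gg\rho_1\gg\delta_2\gg\rho_2\gg\cdots,$$
each sufficiently small in terms of the preceding ones and the parameters. Put $x_j=(R_j\rho_j,0,\dots,0)$ and
$$V_j(x,t)=\lambda_j\,v_j\Big(\frac{x-x_j}{\rho_j},\frac{t}{\lambda_j^{2-p}\rho_j^p}\Big),\qquad a_j:=V_j(0,0)=\lambda_j\kappa_jR_j^{-\gamma}.$$
Let $b_j$ be the correspondingly rescaled coefficient. Fix a cutoff $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and define
$$b=1+\sum_j\chi(x/\delta_j)(b_j-1),\qquad S=\{0\}\cup\bigcup_j\overline B(x_j,\rho_j),\qquad G=B(x_1,\delta_1)\setminus S .$$
Each $b_j$ equals $1$ near the origin and for $|t|\ge T_j\lambda_j^{2-p}\rho_j^p$. So the summands have disjoint supports that shrink to the origin. Thus $b$ is continuous, smooth off the origin, and $|b-1|\le\varepsilon$.

For $|x_j|/2\le r<|x_{j-1}|/2$, the capacity in (1.2) is at most $C\rho_j^{n-p}$. For $2|x_j|\le r\le4|x_j|$, it is at least $c\rho_j^{n-p}$. Consequently,
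$$\text{(1.2) holds}\iff\sum_jR_j^{-\gamma}=\infty.\tag{6.2}$$

Let
$$Z_j=\{\rho_j<|x-x_j|<\delta_j\}\times(-\delta_j,0).$$
Choose a cylinder $P_j=B_r\times(-\tau,0)\subset Z_j$ on which $|V_j-a_j|\le a_j/4$. We require $\delta_{j+1}$ to be so small that $B_{3\delta_{j+1}}\times(-2\delta_{j+1},0)\subset\frac12P_j$.

There is $e_j>0$ such that $b=b_j$ in $Z_j\cap\{t<-e_j\}$ and all balls of index greater than $j$ lie in $B_{e_j}$. After $\delta_{j+1}$ is fixed, we can make $e_j$ as small as we wish through the choice of $\rho_{j+1}$. The estimates below are uniform in all later choices.

### Proof of (a)

Take $k_j=1$ and $\lambda_j=\lambda_*$. For $i=1,2,\dots$, apply Lemma 6.1 with $\kappa=2^{-i}/(20\lambda_*)$ and tolerance $2^{-i}\varepsilon$, and list the resulting solution $\lceil R^\gamma\rceil$ times. Then
$$\sum_jR_j^{-\gamma}=\infty,\qquad\sum_ja_j\le1/10 .$$
So (1.2) holds.

Let $u$ be any solution of (1.4) in $G\times(-1,0)$ with $0\le u\le1$ and zero trace on $\partial B(x_1,\delta_1)$. Put $l_j=5\sum_{i<j}a_i\le1/2$. We prove inductively that
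$$u\le l_{j+1}\quad\text{in }\{\delta_{j+1}/2<|x|<2\delta_{j+1}\}\times(-\delta_{j+1},0).\tag{6.3}$$

By the preceding step, or by the zero trace if $j=1$, we have $u\le l_j$ on the outer lateral boundary of $Z_j$. Take $W$ from Lemma 6.2 with $(\eta,\delta,\rho)=(a_j,\delta_j,\rho_j)$, and set
$$U=\begin{cases}l_j+W(x-x_j,t),&t\le-\delta_j/2,\\ l_j+a_j+V_j,&t>-\delta_j/2.\end{cases}$$
The jump in time is upward, and $b_j=1$ for $t\le-\delta_j/2$. Hence $U$ is a supersolution in $Z_j$ for the coefficient $b_j$. Also $u\le U$ on the parabolic boundary of $Z_j$.

Let $\zeta(x)$ be a cutoff that vanishes on $B_{2e_j}$ and equals $1$ off $B_{3e_j}$, with $|\nabla\zeta|\le2/e_j$. Test the difference of the inequalities for $u$ and $U$ with $(u-U)_+\zeta$. Monotonicity gives, for $t<-e_j$,
$$\int(u-U)_+^2\,\zeta\,dx\le C\iint\big(|\nabla u|^{p-1}+|\nabla U|^{p-1}\big)|\nabla\zeta|\le Ce_j^{\,n-p}+C_je_j^{\,n-1}.$$
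For the last step we used Caccioppoli's inequality for $u$ on $B_{4e_j}\setminus\overline B_{e_j}$ and the boundedness of $\nabla U$.

Since $U\le l_j+3a_j$ in $P_j$, the measure of $\{u>l_j+4a_j\}\cap P_j$ tends to $0$ with $e_j$. Apply (F2) to $1-u$ in finitely many cylinders $B(x',\delta_{j+1}/4)\times(-2\delta_{j+1},0)$, with $\delta_{j+1}/2\le|x'|\le2\delta_{j+1}$, whose halves cover the set in (6.3). For small $e_j$ they avoid $S\times\mathbb R$, and (6.3) follows.

Thus $\operatorname{ess\,lim\,inf}_{z\to0}u\le1/2$. This applies to the potential of height $1$ in Lemma 2.2(ii), with $Z=B(x_1,\delta_1)\times(-1,1)$. So the origin is irregular.

It also applies to the variational solution considered in [GL2], with a datum in $C_c^\infty(B(x_1,\delta_1))$ that takes values in $[0,1]$ and equals $1$ near $S$. That solution does not attain its boundary value at the origin.

### Proof of (b)

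For $i=1,2,\dots$, apply Lemma 6.1 with $\kappa=4^i$, tolerance $2^{-i}\varepsilon$, $R^\gamma\ge4^i$ and $k=\kappa R^{-\gamma}/4$. Give the resulting solution the height $2^{-i}$, and list it $\lceil2^{-i}R^\gamma\rceil$ times. Then
$$\sum_jR_j^{-\gamma}<\infty,\qquad\sum_ja_j=\infty,\qquad\lambda_j\to0 .$$
So (1.2) fails. Since $\tilde A=A$, it remains to show that the complement $E$ of $G\times(-1,1)$ is $A$-thick.

Let $\eta,\lambda,\mathcal N,u$ be as in the definition of thickness. Consider indices $j$ so large that $2\lambda_j\le\eta$ and $\overline B_{2\delta_j}\times[-\delta_j,0]\subset\mathcal N$. Suppose $u\ge l$ in $Z_j$, with $l\le\lambda-\eta$.

On the bottom of $Z_j$ we have $V_j\le\lambda_jk_j=a_j/4$. The same bound holds on the outer lateral boundary when $\rho_j/\delta_j$ is small. On the inner lateral boundary, $V_j\le2\lambda_j\le u-l$. Comparison gives
$$u\ge l+V_j-a_j/4\quad\text{in }Z_j\cap\{t<-e_j\}.$$
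Hence $u\ge l+a_j/2$ in $P_j\cap\{t<-e_j\}$. If $e_j$ is small in terms of $P_j$ and $a_j$, then (F2) applied to $u-l$ gives $u\ge l+a_j/4$ in $\frac12P_j\supset Z_{j+1}$.

Start from $l=0$. Since $\sum a_j=\infty$, after a number of steps independent of $u$ we obtain $u\ge\lambda-\eta$ in some $\frac12P_j$. So $E$ is $A$-thick, and the origin is regular by Lemma 2.2(i). ∎

## References

- [AKP] B. Avelin, T. Kuusi, M. Parviainen, Variational parabolic capacity, *Discrete Contin. Dyn. Syst.* 35 (2015).
- [AP] B. Avelin, M. Parviainen, Wiener's criterion and resolutivity for the $p$-parabolic equation, arXiv:2610.26466.
- [BBGP] A. Björn, J. Björn, U. Gianazza, M. Parviainen, Boundary regularity for degenerate and singular parabolic equations, *Calc. Var. PDE* 52 (2015); arXiv:1310.6845.
- [DGV] E. DiBenedetto, U. Gianazza, V. Vespri, *Harnack's Inequality for Degenerate and Singular Parabolic Equations*, Springer, 2012.
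- [DH] E. DiBenedetto, M. A. Herrero, On the Cauchy problem and initial traces for a degenerate parabolic equation, *Trans. Amer. Math. Soc.* 314 (1989).
- [DPP] J. Droniou, A. Porretta, A. Prignet, Parabolic capacity and soft measures for nonlinear equations, *Potential Anal.* 19 (2003).
- [EG] L. C. Evans, R. F. Gariepy, Wiener's criterion for the heat equation, *Arch. Rational Mech. Anal.* 78 (1982).
- [GKM] R. K. Giri, J. Kinnunen, K. Moring, Supercaloric functions for the parabolic $p$-Laplace equation in the fast diffusion case, *NoDEA* 28 (2021).
- [GL1] U. Gianazza, N. Liao, A boundary estimate for degenerate parabolic diffusion equations, arXiv:1807.06387.
- [GL2] U. Gianazza, N. Liao, A boundary estimate for singular sub-critical parabolic equations, arXiv:2003.05066.
- [GLL] U. Gianazza, N. Liao, T. Lukkari, A boundary estimate for singular parabolic diffusion equations, arXiv:1703.04907.
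- [KKP] R. Korte, T. Kuusi, M. Parviainen, A connection between a general class of superparabolic functions and supersolutions, *J. Evol. Equ.* 10 (2010).
- [KL] T. Kilpeläinen, P. Lindqvist, On the Dirichlet boundary value problem for a degenerate parabolic equation, *SIAM J. Math. Anal.* 27 (1996).
- [KM] T. Kilpeläinen, J. Malý, The Wiener test and potential estimates for quasilinear elliptic equations, *Acta Math.* 172 (1994).
- [Li] N. Liao, Regularity of weak supersolutions to elliptic and parabolic equations: lower semicontinuity and pointwise behavior, *J. Math. Pures Appl.* 147 (2021).
- [Lio] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
- [LS] V. Liskevich, I. I. Skrypnik, Pointwise estimates for solutions of singular quasi-linear parabolic equations, arXiv:1205.1443.
- [LSS] V. Liskevich, I. I. Skrypnik, Z. Sobol, Estimates of solutions for the parabolic $p$-Laplacian equation with measure via parabolic nonlinear potentials, arXiv:1205.1445.
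- [LSW] W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, *Ann. Scuola Norm. Sup. Pisa* 17 (1963).
- [M] V. G. Maz'ya, On the continuity at a boundary point of solutions of quasi-linear elliptic equations, *Vestnik Leningrad. Univ.* 25 (1970).
- [P] I. Petrovskiĭ, Zur ersten Randwertaufgabe der Wärmeleitungsgleichung, *Compositio Math.* 1 (1935).
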